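\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,geometry,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\allowdisplaybreaks

\title{Effective boundary conditions of optimal order\\ for random elliptic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem in a smooth bounded domain of $\R^d$, $d\ge2$, for smooth, uniformly elliptic, stationary random coefficients with range of dependence $\e$. The boundary layer has so far limited the homogenized description of this problem to an error of order $\e$. We show that, seen from the interior, the layer acts as a deterministic local boundary condition with $d-1$ correction terms. The corrected problem describes the ensemble average up to an error $\e^{d-\delta}$ for every $\delta>0$, and a single realization up to a Gaussian fluctuation of size $\e^{d/2}$. The order $d$ is optimal: unless this fluctuation vanishes, no local law is accurate to $o(\e^d)$.

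As an application, extrapolation of plain Dirichlet truncations is a nearly optimal method for the artificial boundary problem of \cite{LO,LOW}. The proof rests on an exact coarse-graining that is valid up to the boundary, and on the smooth dependence of its expectation on the shape of the domain.
\end{abstract}
\tableofcontents

\section{Introduction and Main Results}

We model a conductor in $\R^d$, $d\ge2$, by a symmetric coefficient field $a$ with
\begin{equation}\label{eq:ell}
\lambda|\xi|^2\le\xi\cdot a(x)\xi\le|\xi|^2\qquad\text{for all }x,\xi\in\R^d,
\end{equation}
where $\lambda>0$. The field is drawn from an ensemble $\langle\cdot\rangle$ that is invariant under all translations of $\R^d$ and has unit range: restrictions of $a$ to sets at distance larger than $1$ are independent. We also assume that, with deterministic constants,
\begin{equation}\label{eq:smooth}
|\nabla^ka|\le M_k\qquad\text{for all }k\ge1.
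\end{equation}
Any bounded field of finite range satisfies \eqref{eq:smooth} after mollification on an arbitrarily small scale. We write $a_h$ for the homogenized coefficient.

Lu and Otto \cite{LO} and Lu, Otto and Wang \cite{LOW} asked how well the field of a localized neutral charge can be computed from the medium in a box of size $L$. Zero Dirichlet data give an error $L^{-d}$. They showed that in general one can gain at most the central limit factor $L^{-d/2}$, and their algorithms almost achieve this for $d\le4$. Much of the construction in \cite{LOW}, namely the massive terms and the nested boxes, serves to keep away from boundary layers. As explained in \cite[Section 2.2]{LOW}, a Dirichlet condition destroys stationarity, and this leaves no evident way to go beyond the relative accuracy $L^{-1}$.

The same barrier appears in the basic problem of homogenization,
\begin{equation}\label{eq:bvp}
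-\nabla\cdot a(\tfrac\cdot\e)\nabla u_\e=f\ \text{ in }U,\qquad u_\e=g\ \text{ on }\partial U,
\end{equation}
where $U$ is a bounded open set with $C^\infty$ boundary, $f\in C^\infty(\overline U)$ and $g\in C^\infty(\partial U)$. The homogenized solution approximates $u_\e$ to order $\e$, with a logarithm if $d=2$ \cite[Chapter 6]{AKM}. In the whole space, higher-order homogenized equations reach the scale $\e^{d/2}$ of the fluctuations \cite{Gu,DO}. In this paper we ask what a boundary does to a random medium, and to what order its effect is captured by a deterministic local law.

Such a law has the form $\sum_j\e^jA_j\bar u=f$ in $U$ and $\sum_j\e^jB_j\bar u=g$ on $\partial U$, with the following structure.
\begin{itemize}
\item[(A)] $A_j$ is a homogeneous constant-coefficient differential operator of order $j+2$ that does not depend on $U$. It vanishes for odd $j$, and $A_0=-\nabla\cdot a_h\nabla$.
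\item[(B)] $B_0$ is the trace. For $j\ge1$, $B_j=\sum_{1\le|\alpha|\le j}b_{j\alpha}\partial^\alpha$ with $b_{j\alpha}\in C^\infty(\partial U)$, and $b_{j\alpha}(y)$ depends on $U$ and $y$ only through the germ of $U-y$ at the origin. Moreover $B_1=\gamma(n)\cdot\nabla$, where $n$ is the inner normal and $\gamma\in C^\infty(\mathbb S^{d-1};\R^d)$ does not depend on $U$.
\end{itemize}
We solve the law order by order. Thus $\bar u_0$ is the usual homogenized solution of \eqref{eq:bvp}, and for $k\ge1$
\begin{equation}\label{eq:hier}
A_0\bar u_k=-\sum_{j=1}^kA_j\bar u_{k-j}\ \text{ in }U,\qquad \bar u_k=-\sum_{j=1}^kB_j\bar u_{k-j}\ \text{ on }\partial U.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\langle\cdot\rangle$ be a stationary unit-range ensemble satisfying \eqref{eq:ell} and \eqref{eq:smooth}. There exist operators $A_j,B_j$, $0\le j\le d-1$, satisfying \textup{(A)} and \textup{(B)}, and a biquadratic form $Q\ge0$ on $\R^d\times\R^d$, such that the following holds for all $U,f,g$ as above, all $h\in C_c^\infty(U)$ and all $\delta>0$.
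\begin{enumerate}
\item[(i)] With a constant $C$ independent of $\e\in(0,1]$,
\begin{equation}\label{eq:mean}
\Big|\Big\langle\int_Uhu_\e\Big\rangle-\sum_{k=0}^{d-1}\e^k\int_Uh\bar u_k\Big|\le C\e^{d-\delta}.
\end{equation}
\item[(ii)] Let $\bar v\in H^1_0(U)$ solve $A_0\bar v=h$. As $\e\downarrow0$, in law and with all moments,
\[
\e^{-\frac d2}\int_Uh\Big(u_\e-\sum_{0\le k\le d/2}\e^k\bar u_k\Big)\ \longrightarrow\ \mathcal N\Big(0,\int_UQ(\nabla\bar u_0,\nabla\bar v)\Big).
\]
\item[(iii)] Let $J_\e:=\int_U(\nabla u_\e\cdot a(\frac\cdot\e)\nabla u_\e-2fu_\e)$. There are numbers $\bar J_k$ with $\langle J_\e\rangle=\sum_{k<d}\e^k\bar J_k+O(\e^{d-\delta})$, and $\e^{-d/2}(J_\e-\langle J_\e\rangle)$ converges in the same sense to $\mathcal N(0,\int_UQ(\nabla\bar u_0,\nabla\bar u_0))$.
\end{enumerate}
\end{theorem}

For $d=3$, one additional constant-coefficient problem, with boundary data $\bar u_1=-\gamma(n)\cdot\nabla\bar u_0$, brings the error down to the fluctuation scale $\e^{3/2}$. A second one gives the average to order almost $\e^3$. No convexity of $U$ and no arithmetic condition on its normals is needed. For $f=0$ and $g=\xi\cdot x$, part (iii) expands the bias of the representative volume method with Dirichlet conditions.

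The next theorem shows that the boundary terms are present, and that locality ends where Theorem \ref{thm:main} stops.

\begin{theorem}\label{thm:sharp}
In the setting of Theorem \ref{thm:main}:
\begin{enumerate}
\item[(i)] The function $n\mapsto n\cdot\gamma(n)$ is not identically zero, unless $\nabla\cdot a=0$ almost surely. In particular it is not zero for any nonconstant scalar medium.
\item[(ii)] If $Q\not\equiv0$, there are no differential operators $A_d$, independent of $U$, and $B_d$, possibly depending on $U$, for which \eqref{eq:mean} extends to $k\le d$ with an error $o(\e^d)$ for all $U,f,g,h$.
\end{enumerate}
\end{theorem}

We return to the problem of \cite{LO,LOW}. Let the dipole density $\mathsf p\in L^2(\R^d)^d$ be supported in the ball $\mathbb B_\ell$ of radius $\ell$, and let $\nabla u\in L^2$ solve $\nabla\cdot(a\nabla u+\mathsf p)=0$ in $\R^d$. Since the effect of a Dirichlet boundary has an expansion in inverse powers of its radius, it can be removed by extrapolation. Algorithm \ref{alg} does so without computing any corrector, multipole or homogenized coefficient.

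\begin{algorithm}
\caption{Extrapolated Dirichlet truncation in $\mathbb B_L$}\label{alg}
\begin{algorithmic}[1]
\State For $r=L,\frac L2,\dots,\frac LN$, solve $\nabla\cdot(a\nabla u^{(r)}+\mathsf p)=0$ in $\mathbb B_r$, with $u^{(r)}=0$ on $\partial\mathbb B_r$.
\State Return $\tilde u^{(L)}=\sum_{i=1}^N(-1)^{i+1}\binom Ni u^{(L/i)}$.
\end{algorithmic}
\end{algorithm}

\begin{corollary}\label{cor:abc}
For every $\beta<\frac d2$ and $q<\infty$ there is $N$ such that, with $C$ independent of $L\ge N\ell$,
\[
\Big\langle\Big(\int_{\mathbb B_\ell}|\nabla(\tilde u^{(L)}-u)|^2\Big)^{\frac q2}\Big\rangle^{\frac1q}\le CL^{-d-\beta}.
\]
\end{corollary}

Unlike \cite{LOW}, we keep $\ell$ fixed, and we do not make $N$ explicit. In the proof of Theorem \ref{thm:main}, assumption \eqref{eq:smooth} is used only for the expansion of the mean. The central limit theorems around the exact mean hold without it.

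\subsection*{Related Works}

For periodic coefficients the boundary layer depends on arithmetic properties of the normal, and even the first correction may fail to exist \cite{MV}. In uniformly convex domains it was obtained by G\'erard-Varet and Masmoudi \cite{GVM}, with improved rates in \cite{AKMP,SZ}. For constant coefficients and a randomly rough flat wall, a first-order wall law is proved in \cite{GV}. For random coefficients, half-space correctors were constructed in \cite{FR}, and regularity in domains is studied in \cite{BFJR2}. The closest earlier work is by Bella, Fischer, Josien and Raithel \cite{BFJR}. They prove decay estimates of optimal order for the first-order boundary layer corrector in a half-space, and apply them to the representative volume method. We know of no earlier result on effective boundary conditions of higher order for random coefficients, or on the centering in Theorem \ref{thm:main}(ii) for curved domains.

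In the whole space, Gaussian fluctuations are described in \cite{GuM,AKM2,GO,DGO,DO}. Central limit theorems in bounded domains, centered at the exact mean, appear in \cite{BSW,Due2}. That ensemble averages can be expanded further than single realizations was discovered by Bourgain \cite{Bou}. In the whole space the order is almost $2d$ at small contrast \cite{KL,DLP}, and Duerinckx \cite{Due} reached almost $d$ for Gaussian fields of any contrast. Theorem \ref{thm:sharp} shows that in a bounded domain the order $d$ is the limit. Artificial boundary conditions for correlated media are treated in \cite{CW}. Extrapolation in a mass parameter is used in \cite{GM,GO}.

Our coarse-graining is the Gaussian block-spin transformation of renormalization theory \cite{BW}, and a close relative of the localized orthogonal decomposition \cite{MP}. The idea of averaging a quasi-local coarse operator comes from \cite{GP,FGP}. Improving a fluctuation exponent from one scale to the next follows the spirit of \cite{AKM2,GO}, and the boundary layer ansatz is the classical one of \cite{VL}.

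\section{Ideas Behind the Expansion}

We write $[x]:=1+|x|$ and $|\xi|_b^2:=\xi\cdot b\xi$. The norm and scalar product of $L^2(\R^d)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We set $\|X\|_q:=\langle|X|^q\rangle^{1/q}$, and bounds in this norm are meant for every $2\le q<\infty$. A bound by $R^{s+}$ means a bound by $C_\delta R^{s+\delta}$ for every $\delta>0$. Likewise $r^{-\infty}$ and $\rho^\infty$ stand for arbitrary powers. Linear maps $T^R$ between Fr\'echet spaces are $O(R^{s+})$ if the family $R^{-s-\delta}T^R$, $R\ge1$, is equicontinuous for every $\delta>0$. Functions in $H^1_0(D)$ are extended by zero.

\subsection{The Coarse-Grained Energy}

Fix a radial Schwartz function $\chi$ with $0\le\hat\chi\le1$, $\hat\chi=1$ on $\mathbb B_1$ and $\hat\chi=0$ outside $\mathbb B_2$. Let $\chi_r$ be convolution with $r^{-d}\chi(\cdot/r)$, and write $\chi=\chi_1$. Then $\chi_r\chi_{r'}=\chi_{r'}$ for $r'\ge2r$, and $\chi_rf-f=O(r^\infty)$ for smooth $f$.

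Let $b$ be a symmetric field satisfying \eqref{eq:ell} and let $D$ be open. For a pair $z=(w,p)$ of a function and a vector field in $L^2(\R^d)$, define
\begin{equation}\label{eq:E}
E[b,D](z):=\min_{\varphi\in H^1_0(D)}\Big\{\int_D|\nabla\varphi+\chi p|_b^2+\|\chi\varphi-w\|^2\Big\}.
\end{equation}
The minimizer solves $H\varphi=\chi w+\nabla\cdot b\chi p$ in $D$, where $H=H[b,D]:=-\nabla\cdot b\nabla+\chi^2$. We have $E(z)=(z,Ez)$ for the symmetric operator
\begin{equation}\label{eq:K}
Ez=(w,0)+Kz,\qquad Kz:=\big(-\chi\varphi,\ \chi1_Db(\nabla\varphi+\chi p)\big).
\end{equation}
Subscripts $w$ and $p$ denote components and blocks. The term $\chi^2$ localizes, as the massive term in \cite{LOW} does, but it only sees local averages of $\varphi$. As a result $K$ has a smooth kernel.

We abbreviate
\[
K_R:=K[a(R\,\cdot),D],\qquad\bar K_R:=\langle K_R\rangle,\qquad V_R:=K_R-\bar K_R,\qquad K_h:=K[a_h,D],
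\]
and define $E_R$ and $\bar E_R$ accordingly. So $R\ge1$ is the coarse-graining scale in units of the correlation length.

\subsection{Two Identities}

The first identity recovers \eqref{eq:bvp}. Let $\e=\rho/R$ and $D=U/\rho$. Take any extensions $f,g\in C_c^\infty(\R^d)$ of the data, and set $F:=\rho f(\rho\,\cdot)$ and $p:=(\nabla g)(\rho\,\cdot)$. Then
\begin{equation}\label{eq:id1}
J_\e=\rho^d\min_w\big\{E_R(w,p)-2(F,w)+\|F\|^2\big\}-2\int_Ufg+O(\rho^\infty),
\end{equation}
and the minimizer satisfies, in $L^2$,
\begin{equation}\label{eq:id1b}
\rho\,(w-F)(\cdot/\rho)=\chi_\rho(u_\e-g)+O(\rho^\infty).
\end{equation}
Indeed, minimizing first in $w$ gives $w=\chi\varphi+F$ and leaves $\int_D|\nabla\varphi+\chi p|^2_{a(R\cdot)}-2(\chi F,\varphi)$. This is the rescaled energy for the data $\chi_\rho f,\chi_\rho g$. Poincar\'e's inequality gives $\|w\|\le\|w-\chi\varphi\|+C\rho^{-1}\|\nabla\varphi\|$, so that
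\begin{equation}\label{eq:coer}
E[b,U/\rho]_{ww}\gtrsim\rho^2\qquad\text{for every }b.
\end{equation}

The second identity changes the scale by a factor $\Lambda\ge2$. Put $w^\Lambda:=\Lambda w(\cdot/\Lambda)$ for functions and $P^\Lambda:=P(\cdot/\Lambda)$ for vector fields. Then
\begin{multline}\label{eq:id2}
\Lambda^d\min_{\varphi\in H^1_0(D)}\Big\{\int_D|\nabla\varphi+\chi_{1/\Lambda}P|^2_{b(\Lambda\cdot)}+\|\chi\varphi-w\|^2\Big\}\\
=\min_v\Big\{E[b,\Lambda D](v,P^\Lambda)+\big\|(\Lambda^2-\chi_\Lambda^2)^{-\frac12}(\chi_\Lambda v-w^\Lambda)\big\|^2\Big\}.
\end{multline}
To check it, insert \eqref{eq:E} on the right with the competitor $\varphi^\Lambda$, and minimize in $v$ frequency by frequency. Since $\chi_\Lambda\chi=\chi_\Lambda$, the minimizer is
\begin{equation}\label{eq:v}
v=\chi\varphi^\Lambda-\Lambda^{-2}\chi_\Lambda(\chi_\Lambda\varphi^\Lambda-w^\Lambda),
\end{equation}
and the two penalties add up to $\Lambda^{-2}\|\chi_\Lambda\varphi^\Lambda-w^\Lambda\|^2$. For $P=\chi p$ the left side of \eqref{eq:id2} is $\Lambda^dE[b(\Lambda\cdot),D](w,p)$. The quadratic part in $v$ is $\cH:=E_{ww}+\chi_\Lambda^2(\Lambda^2-\chi_\Lambda^2)^{-1}$. Eliminating $v$ in the same way gives
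\begin{equation}\label{eq:Hinv}
\cH^{-1}=\mathsf N+\mathsf N\chi\big(-\nabla\cdot b\nabla+\Lambda^{-2}\chi_\Lambda^2\big)^{-1}\chi\mathsf N,\qquad\mathsf N:=1-\Lambda^{-2}\chi_\Lambda^2,
\end{equation}
with Dirichlet conditions on $\partial(\Lambda D)$. In particular $\cH\gtrsim\Lambda^{-2}$.

\subsection{Outline}

The kernel $V_R$ turns out to have size $R^{-d/2+}$. Since it is centered, replacing $E_R$ by $\bar E_R$ in \eqref{eq:id1} changes expectations only by $R^{-d+}$, up to a fixed power of $\rho$. The averaged problem is deterministic and local on the scale $\rho$. It has a classical boundary layer expansion in $\rho$, provided that $\bar K_R$ is smooth in the shape of $D$. The coefficients of this expansion depend on $R$, but $u_\e$ does not. Comparing $R$ with $2R$ at the same $\e$ forces the first $d$ of them to converge.

Smoothness in the shape is the main difficulty. Tilting the boundary by an angle $\tau$ moves it by $R\tau$ correlation lengths, so a direct estimate loses a power of $R$ for each derivative. In expectation only relative displacements of nearby points should matter, because distant regions are independent and each can be translated back separately. We prove this by an induction on scales for all joint moments of $K_R$.

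\section{Strategy of the Proof}

\subsection{Locality and Fluctuations}

\begin{lemma}\label{lem:det}
The following holds uniformly in $b$ and $D$.
\begin{enumerate}
\item[(a)] If $\varphi\in H^1_0(D)$ solves $H\varphi=\ell^0+\nabla\cdot\ell^1$, and $\omega=[\cdot-x_0]^N$ with $N\ge0$, then $\|\omega(\varphi,\nabla\varphi)\|\lesssim_N\|\omega(\ell^0,\ell^1)\|$.
\item[(b)] $K$ has a smooth kernel with $|\nabla^jK(x,x')|\lesssim_j[x-x']^{-\infty}$.
\item[(c)] If $(b,D)$ and $(\tilde b,\tilde D)$ agree in $\mathbb B_r(x)$, then $|K(x,x')-\tilde K(x,x')|\lesssim[r]^{-\infty}[x-x']^{-\infty}$.
\item[(d)] If $D=\R^d$, the operator $E$ annihilates $(\chi^2\psi,-\nabla\psi)$ for every Schwartz function $\psi$.
\end{enumerate}
\end{lemma}

In (c) we allow $\tilde D=\R^d$, and also $\tilde D=\emptyset$, for which $\tilde K=0$. We call $D$ \emph{regular} if, in each ball of a fixed radius centered on $\partial D$, it is the epigraph of a function with uniformly bounded derivatives of each order. Estimates for regular domains depend only on this radius and these bounds. They are therefore uniform under translations, and under dilations by factors $\ge1$.

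\begin{lemma}\label{lem:hom}
For regular $D$, $\|K_R(x,x')-K_h(x,x')\|_q\lesssim R^{-1/3}[x-x']^{-\infty}$.
\end{lemma}

\begin{proposition}\label{prop:fluct}
For regular $D$, $\|V_R(x,x')\|_q\lesssim R^{-\frac d2+}[x-x']^{-\infty}$.
\end{proposition}

We use two elementary facts without comment. A quantity bounded both by $R^{-\beta}$ and by $R^C[x]^{-\infty}$ is bounded by $R^{-\beta+}[x]^{-\infty}$. By Minkowski's inequality, a kernel bound $\|V(x,x')\|_q\le\delta[x-x']^{-d-1}$ implies $\|\,\|Vz\|\,\|_q\lesssim\delta\|z\|$ for deterministic $z$.

\subsection{Dependence on the Shape and the Averaged Boundary Layer}

Write $x=(x_\parallel,x_d)$ in some orthonormal coordinates. An \emph{admissible family} consists of domains $D_\tau=\{x_d>\mathsf h_\tau(x_\parallel)\}$, where $\tau$ ranges over a finite-dimensional cube of side at least $1$, and
\begin{equation}\label{eq:adm}
\mathsf h_\tau(0)=0,\qquad|\partial_\tau^k\nabla^j\mathsf h_\tau(x_\parallel)|\le C_{jk}[x_\parallel]^k\quad\text{for }j\ge1,\ k\ge0.
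\end{equation}
These domains are uniformly regular. The maps $\Phi_\tau(x):=(x_\parallel,x_d+\mathsf h_\tau(x_\parallel))$ preserve volume, are uniformly bi-Lipschitz, and take the half-space onto $D_\tau$.

\begin{proposition}\label{prop:shape}
For an admissible family, $k\ge0$ and $\delta>0$ there is $C$ such that
\[
\big|\partial^k_{\tau,x,x'}\bar K_R[D_\tau](x,x')\big|\lesssim R^\delta[x]^C[x-x']^{-\infty}.
\]
\end{proposition}

Let $s$ be a smooth function on $\R^d$ that is positive in $U$, negative outside $\overline U$, constant near infinity, and equal to the signed distance near $\partial U$. Let $\pi$ be the projection onto $\partial U$, and $\zeta$ a cutoff that equals $1$ near $\partial U$ and is supported where $\pi$ is smooth. Fix a smooth $\Theta$ with $\Theta(t)=0$ for $t\le0$ and $\Theta(t)=1$ for $t\ge1$. A \emph{two-scale function} is a smooth function $Z(y,t)$, supported in a fixed compact set in $y$, such that $Z-\Theta Z^+-(1-\Theta)Z^-$ is Schwartz for suitable $Z^\pm(y)$. We set $Z_\rho(x):=Z(\rho x,s(\rho x)/\rho)$. Throughout, $\rho$ is small depending on $U$.

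\begin{proposition}\label{prop:layer}
For $R\ge1$ there are operators $A_j^R,B_j^R=O(R^{0+})$, $j\ge0$, satisfying \textup{(A)} and \textup{(B)} with $a_h$ replaced by a matrix $a_R$. Here $\lambda\le a_R\le1$, and $a_R\to a_h$ as $R\uparrow\infty$. Let $\bar u_k^R$ be the corresponding solutions of the hierarchy \eqref{eq:hier}.

There are formal power series $f^R(y)$, $g^R(y)$, $X(y,t)$ in $\rho$ whose coefficients are two-scale functions, linear in $(f,g)$ and $O(R^{0+})$, such that $X$ has no constant term and
\[
f^R=f\text{ in }U,\qquad g^R=g\text{ on }\partial U,\qquad X^-=0,\qquad g^R+X^+=\sum_k\rho^k\bar u^R_k\text{ in }U.
\]
Denote their truncations at order $N$ by $f_N,g_N,X_N$, and set $F:=\rho(f_N)_\rho$ and $z:=(F+\rho^{-1}(X_N)_\rho,(\nabla g_N)_\rho)$. Then for $D=U/\rho$
\begin{equation}\label{eq:res}
\|(\bar E_Rz)_w-F\|\lesssim_N R^{0+}\rho^{N-\frac d2}.
\end{equation}
\end{proposition}

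\subsection{Other Technical Lemmas}

The first two lemmas produce the central limit scaling. Set $\kappa_0:=1/(3d+6)$.

\begin{lemma}\label{lem:lin}
Let $D$ be regular and $\Lambda\sim R^{\kappa_0}$, and assume $\|V_R(x,x')\|_q\lesssim R^{-\beta}[x-x']^{-\infty}$. Let $\cF_b(v)$ be the sum of $E[b,D](v,p)$, with $p$ deterministic, and a deterministic quadratic polynomial in $v$. Suppose that its quadratic part is $\gtrsim\Lambda^{-2}$ for every $b$. Suppose also that the minimizer $v_h$ of $\cF_{a_h}$ satisfies $\|(v_h,p)-z_*\|\lesssim R^{-1}$ for some deterministic $z_*$ with $\|z_*\|\lesssim\Lambda^{d/2}$. Then $m:=\min\cF_{a(R\cdot)}$ satisfies
\[
\|m-\langle m\rangle-(z_*,V_Rz_*)\|_q\lesssim R^{-\beta}.
\]
\end{lemma}

\begin{lemma}\label{lem:sum}
Let $Y$ be a centered random field. Suppose that for every $r\ge1$, $Y(x)$ is within $r^{-\infty}\mu(x)$ of a function of $a(R\,\cdot)|_{\mathbb B_r(x)}$, where $\mu$ is deterministic and $\int\mu\lesssim R$. Then
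\[
\Big\|\int Y\Big\|_q\lesssim R^{0+}\Big(\int\|Y(x)\|_q^2\ud x\Big)^{\frac12}+R^{-\infty}.
\]
\end{lemma}

The next lemma is the crude pathwise bound from which Proposition \ref{prop:shape} starts.

\begin{lemma}\label{lem:crude}
Let $D_\tau$ be admissible, $S\ge1$ and $|\nabla^kb|\lesssim_kS^k$. Let $\ell_i=\ell_i^0+\nabla\cdot\ell^1_i$, $i=1,2$, with $|\partial^k_{\tau,x}(\ell_i^0,\ell_i^1)|\lesssim_kS^k[x/S]^{-\infty}$. Then $|\partial_\tau^k(\ell_1,H[b,D_\tau]^{-1}\ell_2)|\lesssim_kS^{3k+d}$. The same bound holds for the derivatives of $\int_{D_\tau}\ell_1^1\cdot b\ell_2^1$.
\end{lemma}

The last two lemmas serve Proposition \ref{prop:layer}. For $D=\R^d$, $\bar K_R$ is a convolution. Let $\hat K$ be its symbol and $e:=1+\hat K_{ww}$. The function $e$ is real and even, with derivatives bounded uniformly in $R$. Since $E$ is monotone in $b$,
\begin{equation}\label{eq:e}
\frac{\lambda|\xi|^2}{\lambda|\xi|^2+\hat\chi^2(\xi)}\le e(\xi)\le\frac{|\xi|^2}{|\xi|^2+\hat\chi^2(\xi)}.
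\end{equation}
We write $\mathbb H_n:=\{x\cdot n>0\}$, and $\cS$ for the Schwartz space on $\R$.

\begin{lemma}\label{lem:two}
There are linear maps $\cL_j=O(R^{0+})$ from two-scale functions to $C^\infty(\partial U;\cS)$ such that, for $D=U/\rho$ and $t=s(y)/\rho$,
\[
(\bar K_RZ_\rho)(\tfrac y\rho)=\Theta(t)\big(\hat K(-i\rho\nabla)Z^+\big)(y)+\zeta(y)\sum_{j\le N}\rho^j\cL_jZ(\pi(y),t)+O(R^{0+}\rho^{N+1}[y]^{-\infty}).
\]
For $y\in\partial U$, $\cL_jZ(y,\cdot)$ depends only on $\nabla_y^iZ(y,\cdot)$, $i\le j$, and on the germ of $U-y$. With $n=n(y)$,
\begin{equation}\label{eq:L0}
\cL_0Z(y,t)=\int\bar K_R[\mathbb H_n](tn,x)Z(y,x\cdot n)\ud x-\Theta(t)\hat K(0)Z^+(y).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:1d}
Let $\mathcal T_n$ be the operator $\bar E_R[\mathbb H_n]_{ww}$ acting on functions of $t=x\cdot n$. It maps $\R\Theta\oplus\cS$ bijectively onto $\cS$, and the inverses are equicontinuous as $R$ and $n$ vary.
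\end{lemma}

We will often use the interpolation inequality, valid on cubes of side at least $1$,
\begin{equation}\label{eq:interp}
\|M\|_{C^k}\lesssim\|M\|_{C^0}^{1-k/l}\|M\|_{C^l}^{k/l},\qquad k\le l.
\end{equation}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent\emph{Step 1:} expansion at fixed $R$. We claim that there are numbers $\bar J_k^R=O(R^{0+})$ such that, for $\e=\rho/R$ and all $N$,
\begin{equation}\label{eq:fixedR}
\Big|\Big\langle\int hu_\e\Big\rangle-\sum_{k<N}\rho^k\int h\bar u_k^R\Big|+\Big|\langle J_\e\rangle-\sum_{k<N}\rho^k\bar J_k^R\Big|\lesssim_N R^{0+}\rho^{-3}(\rho^N+R^{-d}).
\end{equation}
For the first term the constant is proportional to $\|(f,g)\|_{C^m}\|h\|_{C^m}$ for some $m$, and does not depend on the support of $h$.

Use \eqref{eq:id1} with the extensions $f_N,g_N$ of Proposition \ref{prop:layer}. Write $z=(w_N,p)$, let $r$ be the residual in \eqref{eq:res}, and drop the index $R$. The minimizer in \eqref{eq:id1} is
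\[
w=w_N-E_{ww}^{-1}\big(r+(Vz)_w\big).
\]
Here $\|z\|\lesssim R^{0+}\rho^{-d/2}$. Since $Vz$ is centered, the resolvent identity gives, for $h_\rho=h(\rho\,\cdot)$,
\[
\big\langle\big(h_\rho,E_{ww}^{-1}(Vz)_w\big)\big\rangle=-\big\langle\big(E_{ww}^{-1}V_{ww}\bar E_{ww}^{-1}h_\rho,(Vz)_w\big)\big\rangle.
\]
By \eqref{eq:coer}, \eqref{eq:res} and Proposition \ref{prop:fluct},
\[
\rho^{d+1}|\langle(h_\rho,w-w_N)\rangle|\lesssim R^{0+}(\rho^{N-1}+\rho^{-3}R^{-d}).
\]
By \eqref{eq:id1b}, up to this error $\langle\int hu_\e\rangle$ equals $\int_Uh\,(g_N+X_N(\cdot,s/\rho))$. As $h$ vanishes to infinite order on $\partial U$, we may replace $X_N$ by $X_N^+$ at the cost $R^{0+}\rho^N$. This proves the first bound in \eqref{eq:fixedR}.

Replacing $w$ by $w_N$ in \eqref{eq:id1} costs at most $C\rho^{d-2}\|r+(Vz)_w\|^2$, whose expectation is $\lesssim R^{0+}\rho^{-2}(\rho^{2N}+R^{-d})$. The expectation of what remains is
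\[
\rho^d\big((z,\bar Kz)+\|w_N-F\|^2\big)-2\int_Ufg_N.
\]
By Lemma \ref{lem:two}, the first term is a finite sum of terms $\rho^k\int Z(y,s(y)/\rho)\ud y$ with two-scale functions $Z$, up to $O(R^{0+}\rho^N)$. Each such integral has an asymptotic expansion in $\rho$. To see this, subtract $\int_UZ^++\int_{U^c}Z^-$, use the coordinates $y=y_0+\rho tn(y_0)$ with $y_0\in\partial U$, and expand in $\rho t$. The coefficients of order $k<N$ do not depend on $N$, since we truncated fixed formal series. This proves \eqref{eq:fixedR}.

\medskip
\noindent\emph{Step 2:} the limit $R\uparrow\infty$. Let $T_j^R:=(A_j^R,B_j^R)$, and let $S_k^R$ be the map $(f,g)\mapsto\bar u_k^R$. The formal series $\sum\rho^jT_j^R$ and $\sum\rho^kS_k^R$ are inverse to each other. By elliptic regularity, $S_k^R=O(R^{0+})$ between spaces of smooth functions.

Fix $k$, $\kappa>0$ and $N>\max\{k,d/\kappa\}$, and let $R$ be large. For $\mu\in[1,2]$, the pairs $(R,\rho)$ and $(\mu R,\mu\rho)$ give the same $\e$. Hence by \eqref{eq:fixedR} the polynomial
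\[
\rho\mapsto\sum_{j<N}\rho^j\int h\,(\bar u_j^R-\mu^j\bar u_j^{\mu R})
\]
is $\lesssim R^{-d+3\kappa+}$ on $[R^{-\kappa},2R^{-\kappa}]$. Its $k$-th coefficient is therefore $\lesssim R^{-d+(k+3)\kappa+}$. This bounds $\bar u_k^R-\mu^k\bar u_k^{\mu R}$ in $H^{-m}(U)$ for some $m$. The same function is $O(R^{0+})$ in every $H^l(U)$. Interpolating with $l$ large, and using that $\kappa$ is arbitrary, we obtain
\begin{equation}\label{eq:cauchy}
S_k^R-\mu^kS_k^{\mu R}=O(R^{-d+})\qquad\text{for all }k.
\end{equation}
The identity $T-T'=T(S'-S)T'$ for formal inverses gives the same bound for $T_k^R-\mu^kT_k^{\mu R}$.

Now sum over dyadic scales. For $k<d$, the operators $R^kS_k^R$ and $R^kT_k^R$ converge at the rate $R^{k-d+}$ to limits $S_k$ and $(A_k,B_k)$. For $k\ge d$ we get $S_k^R=O(R^{-d+})$. Applying the operators to polynomials shows that their coefficients converge in $C^\infty$, so (A) and (B) pass to the limit. The functions $\bar u_k=S_k(f,g)$ solve \eqref{eq:hier}. Since $\rho^k=\e^kR^k$, the choice $\rho=R^{-\kappa}$ in \eqref{eq:fixedR} yields \eqref{eq:mean} with the error $R^{-d+3\kappa+}$. Here $\e=R^{-1-\kappa}$ and $\kappa$ is arbitrarily small, so (i) follows. The same argument for the numbers $\bar J_k^R$ gives the expansion in (iii).

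\medskip
\noindent\emph{Step 3:} fluctuations. Let $(f',g')$ be a second set of data, with homogenized solution $\bar u_0'$. Let $J_\e'$ be the symmetric bilinear form of $J_\e$ evaluated at the two sets. For $(f',g')=(h,0)$ it equals $-\int hu_\e$. In view of Step 2, it suffices to show that $\e^{-d/2}(J'_\e-\langle J_\e'\rangle)$ converges to $\mathcal N(0,\int_UQ(\nabla\bar u_0,\nabla\bar u_0'))$ with all moments.

Take $\Lambda=1/\rho\sim R^{\kappa_0}$. In \eqref{eq:id1}, choose an extension $g$ that equals $\bar u_0$ in $U$. For the coefficient $a_h$ the minimizer is then $F+O(\rho^\infty)$, by \eqref{eq:id1b}. So Lemma \ref{lem:lin} applies with $z_*=(F,p)$. By polarization, in $\|\cdot\|_q$,
\[
J_\e'-\langle J'_\e\rangle=\rho^d(z_*',V_Rz_*)+O(\rho^dR^{-\frac d2+}).
\]
Introduce the stationary matrix field $\Xi_R(x):=\int V_R[\R^d]_{pp}(x,x')\ud x'$, and let $Y:=z_*'\cdot V_Rz_*-1_D\,p'\cdot\Xi_Rp$. This field is supported in $\{|x|\lesssim1/\rho\}$. Since $F$, $F'$ and $\nabla p$ are $O(\rho)$, Proposition \ref{prop:fluct} and Lemma \ref{lem:det}(c) give
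\[
\|Y(x)\|_q\lesssim R^{-\frac d2+}\big(\rho+[\operatorname{dist}(x,\partial D)]^{-1}\big).
\]
Lemma \ref{lem:sum} now yields
\begin{equation}\label{eq:clt}
\e^{-\frac d2}(J_\e'-\langle J_\e'\rangle)=\rho^{\frac d2}\int_Dp'\cdot R^{\frac d2}\Xi_R\,p+O(\rho^{\frac12}R^{0+}).
\end{equation}

Consider a joint cumulant of $R^{d/2}\Xi_R$ at $m$ points that form a set of diameter $r$. It is $\lesssim R^{0+}$ by Proposition \ref{prop:fluct}. It is also $\lesssim R^{md/2}[r]^{-\infty}$, by Lemma \ref{lem:det}(c) and the finite range. So it is $\lesssim R^{0+}[r]^{-\infty}$. The $m$-th cumulant of the main term in \eqref{eq:clt} is thus $\lesssim R^{0+}\rho^{(m-2)d/2}$, which tends to zero for $m\ge3$. Moreover
\[
\e^{-d}\operatorname{Var}(J_\e')=\int_UQ_R(\nabla\bar u_0,\nabla\bar u_0')+O(\rho^{\frac12}R^{0+}),\qquad
Q_R(\xi,\eta):=R^d\int\big\langle\eta\cdot\Xi_R(0)\xi\ \eta\cdot\Xi_R(x)\xi\big\rangle\ud x\ge0.
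\]
Apply this to affine $\bar u_0,\bar u_0'$, with the pairs $(R,\rho)$ and $(\mu R,\mu\rho)$. It gives $|Q_R-Q_{\mu R}|\lesssim R^{-\kappa_0/2+}$, so $Q_R$ converges to a limit $Q$. All moments in \eqref{eq:clt} then converge to those of the stated Gaussian law. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}

Let $u\in H^1_0(U)$ and $u'\in H^1_0(U')$ solve \eqref{eq:bvp} with the same $f$ in open sets $U\subset U'$. Then
\begin{equation}\label{eq:pyth}
\int f(u'-u)=\int|\nabla(u'-u)|^2_{a(\cdot/\e)}.
\end{equation}

\noindent\emph{Step 1:} proof of (i). Suppose that $n\cdot\gamma(n)\equiv0$. Let $\Sigma=\{x\cdot a_h^{-1}x=1\}$, $U'=\{x\cdot a_h^{-1}x<2\}$ and $U=U'\setminus\Sigma$. Subtract a constant from the fundamental solution of $A_0$ and cut it off. This gives $\bar u\in C_c^\infty(U')$ with $\bar u=0$ and $\nabla\bar u\ne0$ on $\Sigma$, such that $f:=A_0\bar u$ vanishes near $\Sigma$. In $U'$ and in both components of $U$ we have $\bar u_0=\bar u$ and $\bar u_1=0$. By \eqref{eq:mean}, the expectation of \eqref{eq:pyth} is $o(\e)$.

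Let $\phi_i$ be the correctors, see Appendix \ref{app:stoch}. The two-scale expansion there needs no cutoff for compactly supported $\bar u$. It shows that $u'-\bar u-\e\phi_i(\frac\cdot\e)\partial_i\bar u$ has expected Dirichlet energy $O(\e^2|\log\e|)$. So $\theta:=\bar u+\e\phi_i(\frac\cdot\e)\partial_i\bar u-u$ has expected Dirichlet energy $o(\e)$. The trace and Poincar\'e inequalities on the balls $\mathbb B_{2\e}(y)$, $y\in\Sigma$, give
\[
\int_\Sigma\Big\langle\inf_c\fint_{\Sigma\cap\mathbb B_\e(y)}|\phi_i(\tfrac\cdot\e)\partial_i\bar u-c|^2\Big\rangle\ud y\lesssim\e^{-1}\Big\langle\int|\nabla\theta|^2\Big\rangle\longrightarrow0.
\]
By \eqref{eq:corr} we may freeze $\nabla\bar u$ at $y$, where it is a nonzero multiple of the normal. The field $\nabla\phi$ is stationary, and it is smooth by \eqref{eq:smooth}. Fatou's lemma shows that, for almost every unit vector $n$, the function $n_i\phi_i$ is almost surely constant on $n^\perp\cap\mathbb B_1$. Hence every vector is an eigenvector of $\nabla\phi(0)$. By stationarity $\partial_j\phi_i=\mu\delta_{ij}$ everywhere, for a scalar field $\mu$. Taking $i\ne j$ gives $\partial_j\mu=\partial_i\partial_j\phi_i=0$ (no sum). So $\mu$ is constant in space, and it vanishes by ergodicity. The corrector equation then reads $\nabla\cdot a=0$.

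\medskip
\noindent\emph{Step 2:} proof of (ii). Suppose that $A_d$ and $B_d$ exist. Let $U=\mathbb B_1$, $U'=\mathbb B_2$, $\bar u\in C_c^\infty(U)$ and $f=\sum_{j\le d}\e^jA_j\bar u$. In both domains all $B_j\bar u$ vanish. By linearity, $\langle\int fu\rangle$ and $\langle\int fu'\rangle$ both equal $\int f\bar u+o(\e^d)$. For $h\in C_c^\infty(U'\setminus\overline U)$, \eqref{eq:pyth} and Poincar\'e's inequality give $\langle(\int hu')^2\rangle=o(\e^d)$. By Theorem \ref{thm:main}(ii) in $U'$, $\int Q(\nabla\bar u,\nabla\bar v)=0$, and hence $Q(\nabla\bar u(0),\nabla\bar v(0))=0$.

The vector $\nabla\bar u(0)$ is arbitrary. So is $\nabla\bar v(0)$. Otherwise the potential of a nonzero dipole at the origin for $A_0$ in $U'$ would vanish in $U'\setminus\overline U$, which analyticity excludes. Thus $Q\equiv0$. \qed

\subsection{Proof of Corollary \ref{cor:abc}}

Since $\nabla u^{(r)}\to\nabla u$ in $L^2$, it suffices to estimate $\nabla(\tilde u^{(L)}-\tilde u^{(2L)})$ for large $L$ and to sum over dyadic scales. We test with $\mathsf p'\in L^2(\mathbb B_\ell)^d$, normalize $\|\mathsf p\|,\|\mathsf p'\|\le1$, and put $f=\nabla\cdot\mathsf p$ and $f'=\nabla\cdot\mathsf p'$. All bounds below are uniform in $\mathsf p'$. Let $G^{(r)}$ be the Dirichlet solution operator of $-\nabla\cdot a\nabla$ in $\mathbb B_r$, where $r$ is one of the radii $L/i$, $2L/i$.

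\medskip
\noindent\emph{Step 1:} smoothing the sources. Let $S=L^{1-\kappa}$, let $\varphi=(-\nabla\cdot a\nabla+S^{-2}\chi_S^2)^{-1}f$ in $\R^d$, and let $\vartheta$ be a cutoff at radius $L^{1-\kappa/2}$. Put $\tilde f:=\vartheta S^{-2}\chi_S^2\varphi$, and define $\tilde f'$ likewise. By Lemma \ref{lem:det}(a), $f=-\nabla\cdot a\nabla(\vartheta\varphi)+\tilde f+O(L^{-\infty})$ in $H^{-1}$, and $\int\tilde f=O(L^{-\infty})$. Hence, with $c$ independent of $r$,
\[
(f',G^{(r)}f)=c+(\tilde f',G^{(r)}\tilde f)+O(L^{-\infty}).
\]
We use the large-scale Lipschitz estimate \cite[Theorem 1.1]{AM} in the following form. There is a random variable $\mathcal X$ with all moments finite such that, for $S\ge\ell$, every solution of $-\nabla\cdot a\nabla v=F$ in $\mathbb B_S$ satisfies
\[
\int_{\mathbb B_\ell}|\nabla v|^2\le\mathcal X^2\Big(\fint_{\mathbb B_S}|\nabla v|^2+S^2\sup|F|^2\Big).
\]
Apply it to $v=(-\nabla\cdot a\nabla+S^{-2}\chi_S^2)^{-1}S^{-2}\chi_S^2\psi$ with $\|\psi\|\le1$. Here $\|\nabla v\|\lesssim S^{-1}$ and $\sup|F|\lesssim S^{-2-d/2}$. By duality, $\|S^{-2}\chi_S^2\varphi\|\lesssim\mathcal XS^{-1-d/2}$. This function has frequencies at most $2/S$, so $|\nabla^m\tilde f|\lesssim_m\mathcal XS^{-1-d-m}$.

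\medskip
\noindent\emph{Step 2:} expansion. Take $U=\mathbb B_1$ and $\e=1/r$. Let $G_\e$ be the solution operator of \eqref{eq:bvp} with $g=0$, and $\bar G_k:=S_k(\cdot,0)$. By Theorem \ref{thm:main} and the uniform boundedness principle, the bilinear form of $G_\e-\sum_{k<d}\e^k\bar G_k$ on functions supported in $\mathbb B_{1/2}$ is bounded in $\|\cdot\|_{2q}$ by $C\e^{d/2}$ times their $C^m$ norms, for some $m$. We expand the arguments in Fourier series multiplied by a cutoff, and increase $m$. Then the same bound holds for the supremum over the unit ball of $C^m_c(\mathbb B_{1/4})$, so the arguments may be random. With $f_r:=\tilde f(r\,\cdot)$ we obtain, in $\|\cdot\|_q$,
\[
(\tilde f',G^{(r)}\tilde f)=\sum_{k<d}r^{d+2-k}(f'_r,\bar G_kf_r)+O\big(L^{-\frac{3d}2+2\kappa(m+d+1)}\big).
\]
Fix $\kappa$ so that the error is $O(L^{-d-\beta})$.

Write $\bar G_k=\bar G_k^\infty+\Gamma_k$, where $\sum\e^k\bar G_k^\infty$ is the formal inverse of $\sum\e^jA_j$ in $\R^d$. The multiplier $\bar G_k^\infty$ is homogeneous of degree $k-2$, so its contribution does not depend on $r$. For $d=2$ and $k=0$ this holds up to $O(L^{-\infty})$, because $\int\tilde f=O(L^{-\infty})$. The remainders $\Gamma_kf_r$ solve \eqref{eq:hier} with zero source and additional boundary data $-\sum_jB_j\bar G^\infty_{k-j}f_r$. Hence $\Gamma_k$ has a smooth kernel on $\mathbb B_{1/2}\times\mathbb B_{1/2}$. Its contribution is
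\[
r^{2-d-k}\iint\Gamma_k(\tfrac{x'}r,\tfrac xr)\,\tilde f'(x')\tilde f(x)\ud x\ud x',
\]
where $|x|,|x'|\lesssim L^{1-\kappa/2}$. By Taylor's formula this is a polynomial in $1/r$ of degree less than $N$, up to $O(\mathcal X^2L^{-2d})$, provided that $N$ is large. Both extrapolations, at $L$ and at $2L$, return the value of such a polynomial at $0$. So their difference is $O(L^{-d-\beta})$. \qed

\subsection{Proof of Proposition \ref{prop:fluct}}

Call $\beta$ good if $\|V_R(x,x')\|_q\lesssim R^{-\beta}$ for all regular $D$. By Lemma \ref{lem:hom}, $\frac13$ is good. We show that if $\beta$ is good, then so is every exponent below $(\beta+\kappa_0\frac d2)/(1+\kappa_0)$. Iterating, every exponent below $\frac d2$ is good, and Lemma \ref{lem:det}(b) supplies the decay.

Let $\Lambda=R^{\kappa_0}\ge2$. We have $K=\chi_{1/2}K\chi_{1/2}$. By polarization it thus suffices to bound the fluctuation of $E_{R\Lambda}(z)$, where $z=(w,p)$ is a sum of two translates of the kernel of $\chi_{1/2}$, multiplied by unit vectors.

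Let $\varphi_h$ be the minimizer in \eqref{eq:E} for $a_h$. By Lemma \ref{lem:det}(a) and Schauder estimates up to the boundary, all derivatives of $\varphi_h$ are bounded in $L^1(D)\cap L^\infty(D)$. Stein's extension theorem \cite[Chapter VI]{St} gives an extension $P$ of $(\nabla\varphi_h+\chi p)|_D$ to $\R^d$ with the same property. Put $w':=w-\chi\varphi_h$. Shifting $\varphi$ by $\varphi_h$, we find
\[
E_{R\Lambda}(z)=\min_{\varphi\in H^1_0(D)}\Big\{\int_D|\nabla\varphi+\chi_{1/\Lambda}P|^2_{a(R\Lambda\cdot)}+\|\chi\varphi-w'\|^2\Big\}+O(\Lambda^{-\infty}).
\]
For the coefficient $a_h$ the minimizer of this problem is $O(\Lambda^{-\infty})$ in $H^1$. By \eqref{eq:v} and \eqref{eq:Hinv}, Lemma \ref{lem:lin} applies to the right side of \eqref{eq:id2}, with the domain $\Lambda D$ and
\[
z_*=\big(\Lambda^{-2}\chi_\Lambda(w')^\Lambda,\ P^\Lambda\big),\qquad\sup|z_*|\lesssim1,\qquad\int|z_*|\lesssim\Lambda^d.
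\]
The field $Y=z_*\cdot V_Rz_*$ satisfies $\|Y(x)\|_q\lesssim R^{-\beta+}|z_*(x)|$. By Lemma \ref{lem:det}(c), Lemma \ref{lem:sum} applies to it with $\mu=|z_*|$. Therefore
\[
\Lambda^d\|E_{R\Lambda}(z)-\bar E_{R\Lambda}(z)\|_q\lesssim R^{-\beta+}\Lambda^{\frac d2}.
\]
Since $R\Lambda=R^{1+\kappa_0}$, this is the claimed improvement. \qed

\subsection{Proof of Proposition \ref{prop:shape}}

\noindent\emph{Step 1:} the induction statement. Consider moments
\[
M(\tau):=\Big\langle\prod_{i=1}^mK^{(i)}(\Phi_\tau\xi_i,\Phi_\tau\xi_i')\Big\rangle,\qquad\mathsf r:=\max_i\{[\xi_i],[\xi_i']\},
\]
where each $K^{(i)}$ is an entry of $K_R[D_\tau]$ or of one of its spatial derivatives. Note that $|M|\lesssim1$. Call $\theta>0$ good if, for all admissible families, all such moments and all $k$,
\begin{equation}\label{eq:ind}
|\partial_\tau^kM|\le CR^{\theta k}\mathsf r^C.
\end{equation}
Here $C$ is independent of $R$ and of the points, and depends on the family only through the constants in \eqref{eq:adm}. Lemma \ref{lem:crude}, with $S=R\mathsf r^2$, and \eqref{eq:smooth} give
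\begin{equation}\label{eq:crudeM}
|\partial_\tau^kM|\lesssim(R\mathsf r^2)^{(d+3)k}.
\end{equation}
So $d+3$ is good.

We show below that the infimum $\theta_*$ of the good exponents is zero. The case $m=1$ and the chain rule then bound $\partial^k_{\tau,x,x'}\bar K_R$ by $R^\delta([x][x'])^C$. Lemma \ref{lem:det}(b) and \eqref{eq:interp} with $l=2k$ add the decay in $x-x'$, which proves the proposition.

Suppose that $\theta_*>0$. Let $\kappa>0$ be small depending only on $d$ and $\theta_*$, let $\Lambda=R^\kappa\ge2$, and let $\theta$ be good. We prove for the moments of $K_{R\Lambda}$ that
\begin{equation}\label{eq:goal}
|\partial^k_\tau M|\le CR^{\theta k+\delta}\mathsf r^C\qquad\text{for all }k\ge1,\ \delta>0.
\end{equation}
Then every exponent above $\theta/(1+\kappa)$ is good, which is a contradiction for $\theta$ close to $\theta_*$. Fix $k$ and $\delta$. We will choose large integers $J$ and then $l$, and finally a small $\eta\le\kappa/2$. If $\mathsf r\ge R^\eta$, then \eqref{eq:goal} follows from \eqref{eq:crudeM}. So let $\mathsf r\le R^\eta$.

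\medskip
\noindent\emph{Step 2:} expansion in the kernel at the smaller scale. Each factor in $M$ has the form $(z',K_{R\Lambda}z)$, where $z$ and $z'$ are fixed Schwartz functions translated to the points $\Phi_\tau\xi'_i$ and $\Phi_\tau\xi_i$. Let $W:=K_R-K_h$ for the domain $\Lambda D_\tau$. In \eqref{eq:id2} take $P=\chi p$, and let $z_h=(v_h,P^\Lambda)$ and $z_h'$ be formed with the minimizers for $a_h$. Let $\Pi$ and $\Pi_a$ be the operator \eqref{eq:Hinv} for $a_h$ and $a(R\,\cdot)$, acting on the $w$-component. Completing the square and iterating $\Pi_a=\Pi-\Pi_aW\Pi$ gives
\begin{equation}\label{eq:born}
\Lambda^d\big(z',(K_{R\Lambda}-K_h)z\big)=\sum_{j<J}(-1)^j\big(z_h',(W\Pi)^jWz_h\big)+(-1)^J\big(Wz_h',\Pi_a(W\Pi)^{J-1}Wz_h\big).
\end{equation}
As $W=\chi_{1/2}W\chi_{1/2}$, we may replace $\Pi$ by $\chi_{1/2}\Pi\chi_{1/2}$, which has a kernel. By \eqref{eq:v}, \eqref{eq:Hinv} and Lemma \ref{lem:det}(a), with $C_0=C_0(d)$,
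\[
|\Pi(x,x')|\lesssim\Lambda^{C_0}\big[\tfrac{x-x'}\Lambda\big]^{-\infty},\qquad|z_h(x)|\lesssim\Lambda^{C_0}\big[\tfrac x\Lambda-\Phi_\tau\xi_i'\big]^{-\infty},
\]
and similarly for $z_h'$. We combine this with $\|\Pi_a\|\lesssim\Lambda^2$, Lemma \ref{lem:hom}, and the inequalities of H\"older and Minkowski. For $\kappa$ small, the last term in \eqref{eq:born} is then $O(R^{-J/4})$ in $\|\cdot\|_q$.

Multiply the $m$ expansions and take the expectation. In every integral substitute $x=\Lambda\Phi_\tau y$, which has constant Jacobian. Up to $O(R^{-J/4})$, $M$ becomes a finite sum of integrals of deterministic factors against moments
\begin{equation}\label{eq:mom}
\Big\langle\prod_\nu W(\Lambda\Phi_\tau y_\nu,\Lambda\Phi_\tau y_\nu')\Big\rangle
\end{equation}
with at most $mJ$ factors. At the cost $R^{-\infty}$ we restrict the integrals to $|y_\nu|\le R^{2\eta}$ and $\Lambda|y_\nu-y_\nu'|\le R^\eta$. Up to explicit terms and fixed powers of $\Lambda$, each deterministic factor is a pairing as in Lemma \ref{lem:crude}, with $b=a_h$ and $S=\Lambda^3$. Its $j$-th derivatives in $\tau$ are therefore $\lesssim\Lambda^{C_1(j+1)}$, with $C_1=C_1(d)$. We require $C_1\kappa\le\theta_*$.

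\medskip
\noindent\emph{Step 3:} clusters. Connect two indices $\nu,\nu'$ if $\Lambda|y_\nu-y_{\nu'}|\le R^\eta$, and call the connected components clusters. They do not depend on $\tau$. By Lemma \ref{lem:det}(c) and the finite range, \eqref{eq:mom} is the product of the moments of the clusters, up to $O(R^{-\infty})$. There are two kinds of clusters.

Suppose first that $\Lambda|y_{\nu,d}|>R^\eta$ throughout the cluster. At the cost $R^{-\infty}$ we replace the domain by $\R^d$ or $\emptyset$. By stationarity and Lemma \ref{lem:det}(b), the moment is then a function of the differences of its arguments, with bounded derivatives. By \eqref{eq:adm}, the $j$-th $\tau$-derivatives of these differences are $\lesssim R^{(2j+1)\eta}$.

Otherwise all points of the cluster lie within $CR^\eta/\Lambda$ of a point $y_*$ with $y_{*,d}=0$. By stationarity we may translate the domain and the points by $-\Lambda\Phi_\tau y_*$. This gives the family defined by
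\[
\tilde{\mathsf h}_\tau(x_\parallel):=\Lambda\big(\mathsf h_\tau(y_{*\parallel}+x_\parallel/\Lambda)-\mathsf h_\tau(y_{*\parallel})\big),
\]
and the points become $\tilde\Phi_\tau(\Lambda(y_\nu-y_*))$ and $\tilde\Phi_\tau(\Lambda(y'_\nu-y_*))$. In the parameter $[y_*]\tau$ this family satisfies \eqref{eq:adm} with the same constants. We expand $W=K_R-K_h$, and apply \eqref{eq:ind} to the moments of $K_R$ and Lemma \ref{lem:crude} to $K_h$.

In both cases, the $j$-th derivatives of the cluster moment are $\lesssim R^{\theta j+C\eta}$ for $j\le l$, with $C$ independent of $\eta$.

\medskip
\noindent\emph{Step 4:} conclusion. Let $\tilde M$ be the expression obtained from $M$ by all these replacements. For $\eta$ small, the product rule gives
\[
\|M-\tilde M\|_{C^0}\lesssim R^{-J/4},\qquad\|\tilde M\|_{C^0}\lesssim1,\qquad\|\tilde M\|_{C^l}\lesssim R^{C_2+\theta l},
\]
where $C_2=C_2(d,m,J)$ does not depend on $l$. By \eqref{eq:crudeM}, $\|M\|_{C^l}\lesssim R^{3(d+3)l}$. Let $l\ge2k$ and $C_2k/l\le\delta$. Then \eqref{eq:interp} yields
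\[
\|\tilde M\|_{C^k}\lesssim R^{\theta k+\delta},\qquad\|M-\tilde M\|_{C^k}\lesssim R^{-J/8+3(d+3)k+\theta k+\delta}.
\]
The choice $J=24(d+3)k$ proves \eqref{eq:goal}. \qed

\subsection{Proof of Proposition \ref{prop:layer}}

\noindent\emph{Step 1:} the interior. Define $A^R=\sum_j\rho^jA_j^R$ as the Taylor series of
\[
\rho^{-2}\,\frac e{1-e}(-i\rho\nabla).
\]
By \eqref{eq:e} and evenness, $e(\xi)=\xi\cdot a_R\xi+O(|\xi|^4)$ with $\lambda\le a_R\le1$. So (A) holds, with uniformly bounded coefficients. Lemma \ref{lem:hom} gives $a_R\to a_h$.

Let $\bar u\in C_c^\infty(\R^d)$. We look for profiles $\mathsf X_j\in C^\infty(\partial U;\R\Theta\oplus\cS)$, $j\ge1$, and set
\[
X(y,t):=\zeta(y)\sum_{j\ge1}\rho^j\mathsf X_j(\pi(y),t),\qquad f^R:=A^R\bar u,\qquad g^R:=\bar u-X^+,\qquad Z:=(\rho^2f^R+X,\ \rho\nabla g^R).
\]
With $\rho z=Z_\rho$, the equation $(\bar E_Rz)_w=F$ reads
\begin{equation}\label{eq:formal}
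X_\rho+(\bar K_RZ_\rho)_w=0.
\end{equation}
By Lemma \ref{lem:two}, the left side splits, as a formal series, into an interior part and a layer part:
\[
\Theta\big(X^++(\hat K(-i\rho\nabla)Z^+)_w\big)\qquad\text{and}\qquad X-\Theta X^++\zeta\sum_j\rho^j(\cL_jZ)_w.
\]
Since $\hat\chi=1$ near the origin, Lemma \ref{lem:det}(d) shows that the whole-space operator $\bar E_R$ annihilates $(g^R,-\rho\nabla g^R)$ as a formal series. We add this pair to $Z^+$, which gives $(\rho^2f^R+\bar u,0)$. Hence the interior part equals
\[
\Theta\big(e(-i\rho\nabla)(\rho^2f^R+\bar u)-\rho^2f^R\big).
\]
It vanishes by the definition of $A^R$, whatever the profiles are.

\medskip
\noindent\emph{Step 2:} the layer. By \eqref{eq:L0} and $\hat K_{ww}(0)=-1$, the coefficient of $\rho^j$ in the layer part at $y\in\partial U$ is
\[
\mathcal T_{n(y)}\mathsf X_j(y,\cdot)+\mathsf F_j(y,\cdot),\qquad\mathsf F_j\in C^\infty(\partial U;\cS).
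\]
There is no term of order $0$. The function $\mathsf F_j$ is linear in the derivatives of $\bar u$ at $y$ of orders $1,\dots,j$, and in the tangential derivatives of $\mathsf X_i$, $i<j$, of order at most $j-i$. By Lemma \ref{lem:1d} we can define recursively
\[
\mathsf X_j(y,\cdot):=-\mathcal T_{n(y)}^{-1}\mathsf F_j(y,\cdot),\qquad B_j^R\bar u:=-\mathsf X_j^+.
\]
By \eqref{eq:L0} and the bounds on $\cL_0$, the map $y\mapsto\mathcal T_{n(y)}$ is smooth with derivatives $O(R^{0+})$. Differentiating the inverse gives the same for $\mathcal T_{n(y)}^{-1}$. By induction, $\mathsf X_j=O(R^{0+})$, and $\mathsf X_j(y,\cdot)$ is a linear combination of $\partial^\alpha\bar u(y)$, $1\le|\alpha|\le j$, with coefficients determined by the germ of $U-y$. For $j=1$ we have $\mathsf F_1=(\cL_0(0,\nabla\bar u))_w$, so the coefficients depend only on $n(y)$. Their smoothness in $n$ follows by taking for $U$ a ball. This proves (B).

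\medskip
\noindent\emph{Step 3:} conclusion. Extend the functions $\bar u_k^R$ to $C_c^\infty(\R^d)$ by a fixed continuous linear operator, and apply the construction to the formal series $\bar u=\sum_k\rho^k\bar u_k^R$. By \eqref{eq:hier}, $f^R=f$ in $U$ and $g^R=\sum_j\rho^jB_j^R\bar u=g$ on $\partial U$. Equation \eqref{eq:formal} holds as a formal series. After truncation, Lemma \ref{lem:two} and Taylor's formula for $\hat K$ bound its left side by $R^{0+}\rho^{N+1}[\rho x]^{-\infty}$. Dividing by $\rho$ and integrating gives \eqref{eq:res}. \qed

\subsection{Proof of Lemma \ref{lem:two}}

For $y$ at a fixed positive distance from $\partial U$, the formula follows from Lemma \ref{lem:det}(b),(c) with an error $\rho^\infty[y]^{-\infty}$. So let $y=y_0+\rho tn$, with $y_0\in\partial U$, $n=n(y_0)$ and $\rho[t]\le c$ for a small $c>0$.

In a coordinate patch, $U$ is the epigraph of some $\mathsf h\in C_c^\infty(\R^{d-1})$. For $\tau=(\rho,y_{0\parallel})$ let
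\[
\mathsf h_\tau(x_\parallel):=\rho^{-1}\big(\mathsf h(y_{0\parallel}+\rho x_\parallel)-\mathsf h(y_{0\parallel})\big).
\]
This defines an admissible family for $0\le\rho\le1$, with $D_\tau=\mathbb H_n$ at $\rho=0$. The sets $D_\tau$ and $(U-y_0)/\rho$ agree in $\mathbb B_{2c/\rho}$. By stationarity and Lemma \ref{lem:det}(c), the left side of the formula minus its first term equals, up to $O(\rho^\infty)$,
\begin{multline*}
I(\rho,y_0,t):=\int\bar K_R[D_\tau](tn,x)\,Z\big(y_0+\rho x,\rho^{-1}s(y_0+\rho x)\big)\ud x\\
-\Theta(t)\int\bar K_R[\R^d](tn,x)\,Z^+(y_0+\rho x)\ud x.
\end{multline*}
Since $s(y_0)=0$, the function $\rho^{-1}s(y_0+\rho x)$ is smooth up to $\rho=0$, where it equals $x\cdot n$. Its derivatives grow polynomially in $x$. By Proposition \ref{prop:shape}, each derivative of $I$ is thus $\lesssim R^\delta[t]^C$.

On the other hand, the ball $\mathbb B_{|t|/2}(tn)$ lies on one side of $\partial D_\tau$, and $|\rho^{-1}s(y_0+\rho x)|\ge|t|/2$ on it. So Lemma \ref{lem:det}(b),(c) gives $|I|\lesssim[t]^{-\infty}$. We apply \eqref{eq:interp}, rescaled to cubes of side comparable to $c/[t]$. It shows that all derivatives of $I$ are $\lesssim R^{0+}[t]^{-\infty}$.

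Now set $\cL_jZ:=\frac1{j!}\partial_\rho^jI|_{\rho=0}$ and use Taylor's formula. The coefficients of an asymptotic expansion are unique, so they do not depend on the patch. By Lemma \ref{lem:det}(c) they do not change if $U$ is modified away from $y_0$. The dependence on $Z$ and formula \eqref{eq:L0} are read off from $I$. \qed

\subsection{Proof of Lemma \ref{lem:1d}}

Write $\mathcal T_n=1+\mathsf k$. For $\varphi\in H^1_0(\mathbb H_n)$, Hardy's inequality gives $\|[x\cdot n]^{-1}\chi\varphi\|\lesssim\|\nabla\varphi\|$. Hence $\|[x\cdot n]^{-1}w\|^2\lesssim\bar E_R(w,0)$. The kernel $\bar K_R[\mathbb H_n]$ is invariant under tangential translations. Inserting $v(x\cdot n)$ multiplied by a tangential cutoff on a large scale, we obtain
\begin{equation}\label{eq:hardy}
\int[t]^{-2}v^2\ud t\lesssim\int v\,\mathcal T_nv\ud t\qquad\text{for }v\in L^2(\R).
\end{equation}
Let $e_n$ be the multiplier with symbol $\xi\mapsto e(\xi n)$. By Lemma \ref{lem:det}(b),(c) and \eqref{eq:interp},
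\begin{equation}\label{eq:split}
\mathsf k=(e_n-1)\Theta+\mathsf k_0,
\end{equation}
where $\mathsf k_0$ has a Schwartz kernel on $\R^2$, uniformly in $R$ and $n$. Since $e(0)=0$, $\mathcal T_n$ maps $\R\Theta\oplus\cS$ into $\cS$.

Let $\mathsf F\in\cS$. By \eqref{eq:hardy}, the solutions of $(\mathcal T_n+\delta)v_\delta=\mathsf F$ are bounded in $[t]L^2$. A weak limit $v$ as $\delta\downarrow0$ solves $\mathcal T_nv=\mathsf F$. From $v=\mathsf F-\mathsf kv$ and \eqref{eq:split} we get first $(1-\Theta)v\in\cS$, and then $e_n(\Theta v)\in\cS$. By \eqref{eq:e}, $\xi^2/e(\xi n)$ is a multiplier of $\cS$ with uniform bounds. Hence $(\Theta v)''\in\cS$, and two integrations give $v\in(c+c't)\Theta+\cS$. The condition $[t]^{-1}v\in L^2$ forces $c'=0$. Every step is bounded by seminorms of $\mathsf F$, uniformly in $R$ and $n$.

Finally let $v\in\R\Theta\oplus\cS$ satisfy $\mathcal T_nv=0$, and put $v_r:=(1-\Theta(\frac tr-1))v$. By \eqref{eq:split} and $e(\xi)=O(|\xi|^2)$, we have $|\mathcal T_nv_r|=|\mathcal T_n(v-v_r)|\lesssim r^{-2}$. Thus $\int v_r\mathcal T_nv_r\lesssim r^{-1}$, and \eqref{eq:hardy} gives $v=0$ as $r\uparrow\infty$. \qed

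\appendix
\section{Deterministic Estimates}

\begin{proof}[Proof of Lemma \ref{lem:det}]
Since $\lambda|\xi|^2+\hat\chi^2\ge\frac\lambda2(1+|\xi|^2)$, the operator $H$ is coercive on $H^1_0(D)$. For (a) we conjugate with a weight, as in \cite{CT}. Let $\omega=(1+\delta\min\{|x-x_0|,r\})^N$. Then $|\nabla\omega|\le N\delta\omega$ and $|\omega(x)/\omega(y)-1|\lesssim_N\delta[x-y]^{N+1}$. So $\omega H\omega^{-1}-H$ has norm $\lesssim_N\delta$ from $H^1_0$ to $H^{-1}$. For small $\delta=\delta(N)$ the conjugated operator is coercive, and $r\uparrow\infty$ gives (a).

The columns of $K(\cdot,x)$ are given by \eqref{eq:K}, with $\chi z$ replaced by $\chi(\cdot-x)$ times a unit vector. Thus (b) follows from (a).

For (c), let $\varphi$ and $\tilde\varphi$ be the two minimizers for such a column. By (a), both are $O(r^{-\infty})$ in $H^1$ outside $\mathbb B_{r/2}(x)$. After a cutoff inside $\mathbb B_r(x)$, $\varphi$ belongs to $H^1_0(\tilde D)$ and solves the equation of $\tilde\varphi$ up to $O(r^{-\infty})$ in $H^{-1}$. Hence $\|\varphi-\tilde\varphi\|_{H^1}\lesssim r^{-\infty}$. We conclude with \eqref{eq:K}, (b) and the symmetry of $K$.

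For (d), the competitor $\varphi=\chi\psi$ has zero energy, and $E\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
Pull back to the half-space by $\Phi_\tau$. The form of $H$ becomes
\[
\int\nabla\varphi\cdot b_\tau\nabla\varphi'+\iint(\chi*\chi)(\Phi_\tau x-\Phi_\tau y)\varphi(x)\varphi'(y)\ud x\ud y,
\]
with $b_\tau=(\nabla\Phi_\tau)^{-1}(b\circ\Phi_\tau)(\nabla\Phi_\tau)^{-T}$. Call this operator $H_\tau$. By \eqref{eq:adm}, $|\partial_\tau^k\Phi_\tau|+|\partial^k_\tau\nabla\Phi_\tau|\lesssim[x]^{2k}$ for $k\ge1$. So $|\partial_\tau^kb_\tau|\lesssim S^k[x]^{2k}$, and the $k$-th derivatives of the kernel are $\lesssim[x]^{2k}[x-y]^{-\infty}$. Thus $\partial_\tau^kH_\tau$ maps $H^1_0$ with weight $[x]^{N+2k}$ to $H^{-1}$ with weight $[x]^N$, with norm $\lesssim S^k$.

By Lemma \ref{lem:det}(a), $H_\tau^{-1}$ preserves each of these weights. The $k$-th derivatives of the transformed sources have weighted norm $\lesssim S^{3k+N+d/2}$. The first claim follows from $\partial H_\tau^{-1}=-H_\tau^{-1}(\partial H_\tau)H_\tau^{-1}$ and the product rule. The second follows from the same change of variables.
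\end{proof}

\section{Stochastic Estimates}\label{app:stoch}

We use the following result for unit-range ensembles, see \cite[Theorem 4.1, Proposition 6.2]{AKM} and \cite{GO}. There are correctors $\phi_i$ and skew-symmetric flux correctors $\sigma_i$, with stationary centered gradients, such that $a(e_i+\nabla\phi_i)=a_he_i+\nabla\cdot\sigma_i$ and
\begin{equation}\label{eq:corr}
\Big\|\Big(\int_{\mathbb B_1(x)}|(\nabla\phi,\phi,\sigma)|^2\Big)^{\frac12}\Big\|_q\lesssim\log^{\frac12}(2+|x|).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:hom}]
By stationarity we may take $x'=0$. Let $\varphi$ and $\varphi_h$ be the minimizers for a column of $K_R(\cdot,0)$ and $K_h(\cdot,0)$, and put $P:=\nabla\varphi_h+\chi p$. By Lemma \ref{lem:det}(a) and Schauder estimates, $|P|+|\nabla P|\lesssim[x]^{-\infty}$ in $D$. Let $\vartheta$ vanish within distance $1/R$ of $D^c$ and equal $1$ beyond distance $2/R$, with $|\nabla\vartheta|\le R$. Set $b=a(R\,\cdot)$ and $\tilde\varphi:=\varphi_h+R^{-1}\phi_i(R\,\cdot)\vartheta P_i$. Then in $D$
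\begin{align*}
b(\nabla\tilde\varphi+\chi p)&=a_hP+\nabla\cdot\big(R^{-1}\sigma_i(R\,\cdot)\vartheta P_i\big)+r,\\
r&:=(1-\vartheta)(b-a_h)P+R^{-1}(a\phi_i-\sigma_i)(R\,\cdot)\nabla(\vartheta P_i).
\end{align*}
The layer $\{\vartheta<1\}\cap D$ has volume $\lesssim1/R$ in each unit ball. So \eqref{eq:corr} gives $\|\,\|r\|\,\|_q\lesssim R^{-1/2+}$. It also shows that $\tilde\varphi-\varphi_h$ and $R^{-1}\sigma_i(R\,\cdot)\vartheta P_i$ are $O(R^{-1+})$ in the same norm. The term with $\sigma_i$ is divergence-free. Hence $H(\varphi-\tilde\varphi)=\nabla\cdot r-\chi^2(\tilde\varphi-\varphi_h)$, and $\varphi-\tilde\varphi$ is $O(R^{-1/2+})$ in $H^1$. Inserting this in \eqref{eq:K} gives $\|K_R(x,0)-K_h(x,0)\|_q\lesssim R^{-1/2+}$. Lemma \ref{lem:det}(b) supplies the decay.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Let $\bar v$ minimize $\langle\cF_{a(R\cdot)}\rangle$, with minimum $\bar m$, and let $\bar z=(\bar v,p)$. By coercivity and Lemma \ref{lem:hom}, $\|\bar z-z_*\|\lesssim\Lambda^{2+d/2}R^{-1/3}$. Completing the square gives
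\[
m=\bar m+(\bar z,V_R\bar z)+O(\Lambda^2\|V_R\bar z\|^2).
\]
In the last term we estimate one factor by the assumption and the other by Lemma \ref{lem:hom}. Then both this term and $(\bar z,V_R\bar z)-(z_*,V_Rz_*)$ are bounded in $\|\cdot\|_q$ by $C\Lambda^{d+2}R^{-1/3-\beta}\lesssim R^{-\beta}$. It remains to subtract the expectation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sum}]
Take $r=R^\eta$ with $\eta>0$ small. Replace $Y$ by its centered local approximation, at the cost $R^{-\infty}$. Divide $\R^d$ into cubes of side $4r$, and group them by parity into $2^d$ classes. Within a class, the integrals $Y_i$ over the cubes are independent and centered. The Marcinkiewicz--Zygmund and Minkowski inequalities give $\|\sum_iY_i\|_q^2\lesssim\sum_i\|Y_i\|_q^2$. By the Cauchy--Schwarz inequality, this is $\lesssim r^d\int\|Y(x)\|_q^2\ud x+R^{-\infty}$.
\end{proof}

\end{document}
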